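\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\def\R{\mathbb R}
\newcommand{\diver}{{\rm div\,}}
\newcommand{\DD}{\mathsf D}
\newcommand{\Dp}{\mathcal D^{1,p}}
\newcommand{\su}{\mathsf u}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Sharp stability with bubbling]{Sharp stability with bubbling for critical anisotropic $p$-Laplacian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<n$. A nonnegative function of bounded energy which solves the critical $p$-Laplacian equation up to a small error $\delta$ is close to a sum of Aubin--Talenti bubbles. With more than one bubble, a rate was known only for the Laplacian. We prove that the distance is at most $C\delta^{1/p}$, for every $p$, every number of bubbles, and every smooth uniformly convex anisotropy. The exponent $1/p$ is optimal in all dimensions whenever the operator is nonlinear. As an application, for $p\ge 2n/(n+2)$ we show that energy solutions of the associated critical diffusion equation vanish with the profile of a single bubble, however large their initial energy is.
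\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, $1<p<n$, $p^*=\frac{np}{n-p}$ and $p'=\frac p{p-1}$. We fix a (symmetric) norm $H$ on $\R^n$, smooth away from the origin and such that $D^2(H^2)$ is positive definite there. This paper concerns approximate solutions of
\begin{equation}\label{eq}
\Delta_p^Hu+u^{p^*-1}=0\quad\text{in }\R^n,
\end{equation}
where $\Delta_p^Hu=\diver(a(\nabla u))$ and $a=H^{p-1}\nabla H$. This is the Euler--Lagrange equation of
$$
I(u)=\frac1p\int H^p(\nabla u)-\frac1{p^*}\int|u|^{p^*}
$$
on $\Dp=\{u\in L^{p^*}(\R^n):\nabla u\in L^p(\R^n)\}$. Its positive solutions are the \emph{bubbles}
$$
U_{\lambda,x_0}(x)=c_{n,p}\left(\frac{\lambda^{\frac1{p-1}}}{\lambda^{p'}+H_0(x-x_0)^{p'}}\right)^{\frac{n-p}p},\qquad\lambda>0,\ x_0\in\R^n,
$$
where $H_0$ is the dual norm of $H$. They are extremals of the Sobolev inequality \cite{CNV}. For the Euclidean norm the classification is due to \cite{CGS} when $p=2$ and, in $\Dp$, to \cite{DMMS,Vetois,Sc} when $p\ne2$. Ciraolo, Figalli and Roncoroni \cite{CFR} proved it for general norms and in convex cones. The finite energy assumption in $\R^n$ has recently been removed, see \cite{Zhang,Le}.

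To use the classification in variational and parabolic problems one needs to know how stable it is. For $0\le u\in\Dp$ we define the \emph{deficit}
$$
\delta(u)=\sup\left\{\int a(\nabla u)\cdot\nabla\phi-\int u^{p^*-1}\phi\ :\ \phi\in\Dp,\ \|\nabla\phi\|_p\le1\right\}.
$$
By Struwe's theorem \cite{Struwe} and its extensions \cite{MW,ACG}, a function with bounded energy and small deficit is close to a sum of weakly interacting bubbles. The question is how close.

For the Laplacian the answer is known. The distance is $O(\delta)$ for one bubble (Ciraolo, Figalli and Maggi \cite{CFM}), and for any number of bubbles if $n\le5$ (Figalli and Glaudo \cite{FG}). Deng, Sun and Wei \cite{DSW} found the sharp rates $\delta|\log\delta|^{1/2}$ for $n=6$ and $\delta^{\frac{n+2}{2(n-2)}}$ for $n\ge7$.

For nonlinear operators, the results we know of allow only one bubble. In the Euclidean case Ciraolo and Gatti \cite{CG} obtained a H\"older rate, and Liu and Zhang \cite{LZ} the sharp rate $\delta^{1/\max\{1,p-1\}}$. Antonini, Ciraolo and Gatti \cite{ACG} obtained a H\"older rate for general norms. They pose as an open problem whether any quantitative estimate holds in the presence of bubbling, even for the Euclidean norm.

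We solve this problem with the optimal rate. Given two bubbles $U_i=U_{\lambda_i,x_i}$ and $U_j=U_{\lambda_j,x_j}$ with $\lambda_j\le\lambda_i$, we measure their interaction by
$$
Q_{ij}=Q_{ji}:=\frac{U_i(x_j)}{U_j(x_j)}=\left(\frac{\lambda_j\lambda_i^{\frac1{p-1}}}{\lambda_i^{p'}+H_0(x_i-x_j)^{p'}}\right)^{\frac{n-p}p}.
$$

\begin{theorem}\label{main}
There is $\vartheta=\vartheta(n,p)>0$ and, for every $M>0$, a constant $C=C(n,p,H,M)$ with the following property. If $u\in\Dp$ is nonnegative and $\|\nabla u\|_p\le M$, then there are bubbles $U_1,\dots,U_k$, with $0\le k\le C$, such that
\begin{equation}\label{stab}
\Big\|\nabla u-\sum_{i=1}^k\nabla U_i\Big\|_p\le C\,\delta(u)^{1/p},\qquad\sum_{i\ne j}Q_{ij}\le C\,\delta(u),
\end{equation}
and
\begin{equation}\label{loj}
-C\,\delta(u)\le I(u)-k\,I(U_{1,0})\le C\,\delta(u)^{1+\vartheta}.
\end{equation}
If $k=1$, the exponent $1/p$ in \eqref{stab} can be replaced by $1/\max\{1,p-1\}$.
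\end{theorem}

If $\Delta_p^Hu+K(x)u^{p^*-1}=0$, then $\delta(u)\le C\|(K-1)u^{p^*-1}\|_{(p^*)'}$. Thus the theorem also applies to the deficit used in \cite{CFM,CG,ACG}.

\begin{theorem}\label{sharp}
Assume that $\Delta_p^H$ is nonlinear, that is, $p\ne2$ or $H^2$ is not a quadratic form. Then there are $c>0$ and positive functions $u_R\in\Dp$ such that, as $R\to\infty$,
$$
\int H^p(\nabla u_R)\to2\int H^p(\nabla U_{1,0}),\qquad0<\delta(u_R)\to0,
$$
and $\|\nabla u_R-\sum_i\nabla U_i\|_p\ge c\,\delta(u_R)^{1/p}$ for every finite family of bubbles $\{U_i\}$.
\end{theorem}

The dependence on the dimension found in \cite{FG,DSW} is therefore peculiar to the linear case. For example, if $n=3$ and $p=2$, the optimal exponent is $1$ when $H^2$ is quadratic and $1/2$ for every other admissible norm.

The superlinear upper bound in \eqref{loj} rules out bubbling for the critical diffusion equation
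\begin{equation}\label{flow}
\partial_t(\su^{p^*-1})=\Delta_p^H\su\quad\text{in }\R^n\times(0,\infty).
\end{equation}
We consider \emph{energy solutions}, namely those satisfying the natural dissipation inequality; see Section \ref{sec:flow} for the definition.

\begin{theorem}\label{thmflow}
Let $p\ge\frac{2n}{n+2}$, and let $\su\ge0$ be an energy solution of \eqref{flow} with $\su(0)\not\equi0$. Then $\su$ vanishes at a finite time $T$, and there are $\lambda>0$ and $x_0\in\R^n$ such that
$$
\left(\frac{p^*-1}{(p^*-p)(T-t)}\right)^{\frac1{p^*-p}}\su(t)\to U_{\lambda,x_0}\quad\text{in }\Dp\text{ as }t\uparrow T.
$$
\end{theorem}

For the Laplacian, convergence to a bubble goes back to del Pino and S\'aez \cite{dPS}, see also \cite{CFM,FG}. It rests there on conformal invariance, which is not available here. When $p=\frac{2n}{n+2}$, \eqref{flow} is the equation $\su_t=\Delta_p^H\su$.

All our results concern the whole space; we do not treat cones. The constant in Theorem \ref{main} is obtained by compactness.

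\subsection*{Strategy of the proof and structure of the paper}
For the Laplacian one linearizes around the sum of the bubbles. For a nonlinear operator this sum is wrong at leading order in the region where two bubbles are comparable, and this is the source of the exponent $1/p$. We therefore compare $u$ with one bubble at a time, through the truncated ratio $z_i=\min\{u/U_i-1,1\}$. The truncation hides the other bubbles, and their effect is recorded in an \emph{excess} $\Lambda_i$.

After collecting preliminary facts in Section \ref{sec:prel}, we prove two estimates on the excess in Section \ref{sec:exc}. The first combines a Picone identity with a Pohozaev-type identity. It shows that, up to $C\delta$, the whole excess is controlled by the part contained in the core of the bubble. The second shows that the terms of order zero are of higher order in the excess. In Section \ref{sec:proof} we consider the most concentrated bubble among those with maximal excess, and show that its core carries a negligible part of it. This forces $\Lambda_i\le C\delta$. Theorems \ref{sharp} and \ref{thmflow} are proved in Sections \ref{sec:sharp} and \ref{sec:flow}. Appendix \ref{app} contains the nondegeneracy of the anisotropic bubbles.

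Several ideas are borrowed. The quantity $\DD$ below, and the reduction to the linearized equation by compactness, follow \cite{FZ,LZ}. Testing against the dilations of the most concentrated bubble is familiar from \cite{FG,DSW}. For the Picone identity see \cite{AH}, and for sublinear test functions see \cite{BG}. The use of a one-sided inequality like \eqref{loj} to exclude bubbling along a flow is due to Brendle \cite{Brendle}.

\section{Preliminary results}\label{sec:prel}

We write $f\simeq g$ if $cf\le g\le Cf$, and set
$$
q=p^*-1,\quad\gamma=\frac{n-p}{p-1},\quad V=\frac{H^p}p,\quad U=U_{1,0},\quad v=1+H_0^{p'},\quad d\mu=U^{p^*}dx.
$$
Then $U=c_{n,p}v^{-(n-p)/p}\simeq(1+|x|)^{-\gamma}$, and
\begin{equation}\label{gradU}
H^p(\nabla U)=c\,H_0^{p'}U^{p^*},\qquad|\nabla U|^p+U^{p^*}\simeq v\,U^{p^*}.
\end{equation}
The transformations $u\mapsto\lambda^{\frac{n-p}p}u(x_0+\lambda\,\cdot)$ preserve $I$, $\delta$, $Q_{ij}$ and the relevant norms. We work \emph{in the frame of $U_i$} when we use them to normalize $U_i=U$.

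\subsection{Pointwise inequalities}
For $\xi,\eta\in\R^n$ let
$$
\DD=\DD(\xi,\eta)=(|\xi|+|\eta|)^{p-2}|\eta|^2,
$$
which is increasing and doubling in $|\eta|$. Since $a=\nabla V$, $D^2V(\xi)\simeq|\xi|^{p-2}{\rm Id}$ and $|D^3V(\xi)|\le C|\xi|^{p-3}$, we have
\begin{gather}
(a(\xi+\eta)-a(\xi))\cdot\eta\simeq|a(\xi+\eta)-a(\xi)|\,|\eta|\simeq\DD,\label{V1}\\
|\xi|\,|a(\xi+\eta)-a(\xi)-D^2V(\xi)\eta|\le C\DD\qquad(\xi\ne0).\label{V2}
\end{gather}
For $|z|\le1$ and $\epsilon>0$ we also have
\begin{equation}\label{V3}
\big(|a(\xi+\eta)-a(\xi)|\,|\xi|+|\xi|^{p-1}|\eta|\big)|z|\le\epsilon\DD+C_\epsilon|\xi|^pz^2,
\end{equation}
and the same holds with $\epsilon$ and $C_\epsilon$ exchanged. Indeed, if $|\eta|\ge L|\xi|$ with $L\ge 1$, the left side is at most $C(L^{-1}+L^{1-p})\DD$. Otherwise $\DD$ is comparable to $|\xi|^{p-2}|\eta|^2$, with constants depending on $L$, and Young's inequality applies.

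Finally, $|\eta|^p\le C(\DD+|\xi|^p)$. For vector fields $\xi,\eta$ bounded in $L^p$, we have (using H\"older's inequality if $p<2$)
\begin{equation}\label{V4}
\|\eta\|_p^{\max\{2,p\}}\le C\int\DD(\xi,\eta).
\end{equation}

\subsection{Decomposition into bubbles}
The following is \cite[Theorem 1.2]{ACG}, which relies on the classification in \cite{CFR}. If the energy is eventually at most half that of a bubble, testing with $u$ gives the statement with $k=0$.

\begin{proposition}\label{struwe}
Consider a sequence of nonnegative functions $u$, bounded in $\Dp$, with $\delta(u)\to0$. Along a subsequence, there are $k\ge0$ and sequences of bubbles $U_1,\dots,U_k$ such that $u-\sum_iU_i\to0$ in $\Dp$ and
$$
\frac{\lambda_i}{\lambda_j}+\frac{\lambda_j}{\lambda_i}+\frac{|x_i-x_j|^2}{\lambda_i\lambda_j}\to\infty\qquad(i\ne j).
$$
\end{proposition}

In particular $Q_{ij}\to0$, and in the frame of $U_i$ we have $u\to U$ in $L^1_{\rm loc}$.

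\begin{lemma}\label{two}
Let $K\ge4$ and $\lambda_j\le\lambda_i$. If $Q_{ij}$ is small enough then, with constants depending on $K$,
$$
\int_{\{U_j\le KU_i\}}|\nabla U_j|^p+\int_{\{U_i\le KU_j\}}|\nabla U_i|^p\le CQ_{ij}\le C'\|U_j\|^p_{L^{p^*}(\{U_i>KU_j\})}.
$$
\end{lemma}

\begin{proof}
Work in the frame of $U_j$, and set $\lambda=\lambda_i\ge1$, $L=\lambda+|x_i|$ and $R=\lambda^{-1/p}L\le L$. Since $U_i\simeq\lambda^{\gamma/p}(\lambda+|x-x_i|)^{-\gamma}$, we have $Q_{ij}\simeq R^{-\gamma}$ and
$$
\frac{U_j}{U_i}\simeq\Big(\frac R{1+|x|}\Big)^\gamma\ \text{ in }B_{L/2},\qquad\frac{U_j}{U_i}\le C\lambda^{-\gamma/p}\ \text{ outside }B_{L/2}.
$$
For $r\ge1$, both $\|\nabla U\|^p_{L^p(B_r^c)}$ and $\|U\|^p_{L^{p^*}(B_r^c)}$ are comparable to $r^{-\gamma}$. The set $\{U_j\le KU_i\}$ does not meet $B_{cR}$, which bounds the first integral.

If $\lambda\ge\lambda_0(K)$, then $\{U_i\le KU_j\}\subset B_{CR}\subset B_{L/2}$. There $|\nabla U_i|\le CR^{-\gamma-1}$, and the two remaining bounds follow. If $\lambda\le\lambda_0(K)$, then $|x_i|\simeq R$ and $\{U_i>KU_j\}$ contains a ball $B_{cR}(x_i)$ on which $U_j\simeq R^{-\gamma}$. This gives both bounds again.
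\end{proof}

\subsection{The linearized equation}
Let $A=D^2V(\nabla U)$, so that $A\nabla U=(p-1)a(\nabla U)$. For perturbations of the form $U\zeta$, the linearization of \eqref{eq} at $U$ is
\begin{equation}\label{lin}
-\diver(U^2A\nabla\zeta)=(p^*-p)U^{p^*}\zeta.
\end{equation}
We set $\mathcal E(\zeta,\varphi)=\int U^2A\nabla\zeta\cdot\nabla\varphi$. Differentiating $U_{\lambda,x_0}$ with respect to its parameters gives the following space of bounded solutions of \eqref{lin}:
$$
\mathcal Z={\rm span}\Big\{1-\frac pv,\ \frac{\partial_1U}U,\dots,\frac{\partial_nU}U\Big\}.
$$

\begin{lemma}\label{nondeg}
Let $\zeta\in L^2(\mu)\cap W^{1,1}_{\rm loc}(\R^n\setminus\{0\})$ with $\mathcal E(\zeta,\zeta)<\infty$. Assume that $\mathcal E(\zeta,\varphi)=(p^*-p)\int\zeta\varphi\,d\mu$ for every smooth $\varphi$ whose gradient has compact support in $\R^n\setminus\{0\}$. Then $\zeta\in\mathcal Z$.
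\end{lemma}

The proof is given in Appendix \ref{app}.

\section{The excess with respect to one bubble}\label{sec:exc}

In this section $u\ge0$, $\|\nabla u\|_p\le M$ and $\delta=\delta(u)$. We do not assume that $u$ is close to $U$ in $\Dp$. Define
$$
z=\min\Big\{\frac uU-1,\,1\Big\}\in[-1,1],\qquad w=Uz\in\Dp,\qquad Y=U\nabla z=\nabla w-z\nabla U,
$$
and
$$
d=\DD(\nabla U,Y),\qquad e=d+(|\nabla U|^p+U^{p^*})z^2,\qquad\Lambda=\int e,\qquad\Lambda^-=\int_{\{z<0\}}e.
$$
We call $\Lambda$ the \emph{excess} of $u$ with respect to $U$. It is unchanged if we transform $u$ and the bubble simultaneously. By the doubling property of $\DD$,
\begin{equation}\label{equiv}
e\simeq\DD(\nabla U,\nabla w)+(|\nabla U|^p+U^{p^*})z^2.
\end{equation}
Subtracting the equations of $u$ and $U$, for every $\phi\in\Dp$ we have
\begin{equation}\label{diff}
\int(a(\nabla u)-a(\nabla U))\cdot\nabla\phi=\int(u^q-U^q)\phi+O(\delta\|\nabla\phi\|_p).
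\end{equation}
If $\phi=0$ on $\{z=1\}$, then $u$ may be replaced by $U+w$ in \eqref{diff}.

\subsection{Weighted inequalities}

\begin{lemma}\label{hardy}
{\rm(i)} If $\phi\in\Dp$, $\phi\ge-U$ and $y=\min\{\phi/U,1\}$, then
$$
\int(|\nabla U|^p+U^{p^*})y^2\le C\int\DD(\nabla U,\nabla\phi).
$$
{\rm(ii)} Let $b:[-1,1]\to[0,1]$ be Lipschitz, with $|(b(y)y^2)'|\le2b(y)|y|$. Let $g=b(z)z^2$ and $\kappa=\frac{3n}{3n-1}$. Then, with $C$ independent of $b$,
$$
\int b(z)e\le C\int b(z)d+C\int g\,d\mu,\qquad\|g\|_{L^\kappa(\mu)}\le C\int b(z)e.
$$
\end{lemma}

\begin{proof}
(i) Test the equation of $U$ with $2y\phi-y^2U$. This function is at least $y^2U$, and its gradient is $2y\nabla\phi-y^2\nabla U$. Hence
$$
\int(H^p(\nabla U)+U^{p^*})y^2\le2\int y\,a(\nabla U)\cdot\nabla\phi,
$$
and we conclude by \eqref{V3}.

(ii) Testing the equation of $U$ with $Ug$ gives
$$
\int H^p(\nabla U)g\le\int g\,d\mu+C\int b(z)|\nabla U|^{p-1}|Y||z|,
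$$
and the first inequality follows from \eqref{V3}.

For the second, let $r=p^*\frac{n-1}n=1+\frac{p^*}{p'}$ and $m(x)=\min\{|x|,1\}^{1/2}$. Outside $B_1$ we have $U^{r-1}\le C|\nabla U|^{p-1}$ by \eqref{gradU}, so $|\nabla(U^rg)|\le Cb(z)e$ there. In $B_2$ we have $d\ge c|x||Y|^2$ if $p\ge2$, and $d\ge c\min\{|Y|^2,|Y|\}$ if $p<2$. In both cases $|x|^{1/2}|\nabla g|\le Cb(z)e$ in $B_2$. The divergence theorem, applied to $g|x|^{-1/2}x$ times a cut-off function, gives
$$
\int_{B_1}|x|^{-1/2}g\le C\int_{B_2}(g+|x|^{1/2}|\nabla g|).
$$
Therefore $\|\nabla(mU^rg)\|_1\le C\int b(z)e$. By the Sobolev inequality, $\|mg\|_{L^{n/(n-1)}(\mu)}$ satisfies the same bound. Since $1/m\in L^{3n/2}(\mu)$, H\"older's inequality concludes the proof.
\end{proof}

\subsection{An integral inequality}
We use the equation in two ways.

\begin{lemma}\label{linearize}
Let $\varphi$ be locally Lipschitz, with $|\varphi|\le\Theta$ and $U|\nabla\varphi|\le\Theta|\nabla U|$ for a bounded function $\Theta$. Then
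$$
\Big|\mathcal E(z,\varphi)-(p^*-p)\int z\varphi\,d\mu\Big|\le C\int\Theta e+C\delta\|\Theta\|_\infty.
$$
\end{lemma}

\begin{proof}
Use $\phi=U\varphi(1-z^2)$ in \eqref{diff}. We have
$$
|\nabla(U\varphi)|\le2\Theta|\nabla U|,\qquad|\nabla\phi-\nabla(U\varphi)|\le C\Theta(|z||\nabla U|+|\nabla w|).
$$
By \eqref{V1}--\eqref{V3} and \eqref{equiv}, the integrand on the left of \eqref{diff} equals $A\nabla w\cdot\nabla(U\varphi)+O(\Theta e)$. The integrand on the right equals $qz\varphi U^{p^*}+O(\Theta e)$. Finally,
$$
\int A\nabla w\cdot\nabla(U\varphi)=\mathcal E(z,\varphi)+\int A\nabla U\cdot\nabla(Uz\varphi)=\mathcal E(z,\varphi)+(p-1)\int z\varphi\,d\mu.\qedhere
$$
\end{proof}

\begin{lemma}[Picone identity]\label{picone}
Let $\beta$ be Lipschitz on $[-1,1]$, with $\beta(1)=0$ and $\beta=0$ on $[-1,-\frac34]$. Let $h=1+z$ and $\phi=Uh^{1-p}\beta(z)$. Then
$$
\int\big(\beta'(z)P-p\beta(z)B\big)=\int(h^{p^*-p}-1)\beta(z)\,d\mu+O(\delta\|\nabla\phi\|_p),
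$$
where $P,B$ are functions which satisfy $P\simeq d$ and $0\le B\le Cd$ on $\{z\ge-\frac34\}$.
\end{lemma}

\begin{proof}
Put $\xi=\nabla U+Y/h$ and
$$
P=(a(\xi)-a(\nabla U))\cdot Y,\qquad B=V(\nabla U)-V(\xi)-a(\xi)\cdot(\nabla U-\xi).
$$
The bounds follow from \eqref{V1} and the convexity of $V$. On $\{-\frac34\le z<1\}$ we have $a(\nabla u)=h^{p-1}a(\xi)$, and hence
\begin{align*}
a(\nabla u)\cdot\nabla\phi&=\beta\,a(\xi)\cdot\big(\xi+p(\nabla U-\xi)\big)+\beta'a(\xi)\cdot Y,\\
a(\nabla U)\cdot\nabla(U\beta(z))&=p\beta V(\nabla U)+\beta'a(\nabla U)\cdot Y.
\end{align*}
Since $a(\xi)\cdot\xi=pV(\xi)$, the difference is $\beta'P-p\beta B$. All these terms vanish a.e.\ outside that set. Now test the equation of $u$ with $\phi$, test that of $U$ with $U\beta(z)$, and subtract.
\end{proof}

The next estimate expresses the attraction between bubbles. It is here that the sign of $u$ is essential.

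\begin{proposition}\label{core}
There are $R_0\ge 1$ and $C$, depending only on $n,p,H,M$, such that
\begin{equation}\label{core1}
\Lambda\le C\int_{B_{R_0}}e+C\delta.
\end{equation}
Moreover,
\begin{equation}\label{core2}
\Lambda^-\le C\int z^2d\mu+C\delta,\qquad\Big|\int z\,d\mu\Big|\le C\int\frac ev+C\delta.
\end{equation}
\end{proposition}

\begin{proof}
Using $\phi=\min\{w,0\}$ in \eqref{diff}, we get
$$
\int_{\{z<0\}}\DD(\nabla U,\nabla w)\le C\int z^2d\mu+C\delta.
$$
The bound on $\Lambda^-$ follows from Lemma \ref{hardy}(i), applied to this $\phi$, and \eqref{equiv}.

The function $\zeta_0=1-p/v$ solves \eqref{lin}. The field $U^2A\nabla\zeta_0$ is $O(|x|)$ at the origin and $O(|x|^{1-n-\gamma})$ at infinity. Hence $\mathcal E(z,\zeta_0)=(p^*-p)\int z\zeta_0\,d\mu$, that is,
$$
\mathcal E(z,1/v)-(p^*-p)\int\frac zv\,d\mu=-\frac{p^*-p}p\int z\,d\mu.
$$
Since $1/v$ is a constant multiple of a power of $U$, Lemma \ref{linearize} applies with $\varphi=1/v$ and $\Theta=C/v$. This gives the second bound in \eqref{core2}.

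Now apply Lemma \ref{picone} with a fixed $\beta$ such that $\beta(y)=1-y$ on $[-\frac12,1]$. The integrand on the left is at most $-cd$ on $\{z\ge0\}$, and it is $O(d)$ on $\{z<0\}$. Also $(h^{p^*-p}-1)\beta(z)=(p^*-p)z+O(z^2)$. Thus
$$
c\int_{\{z\ge0\}}d\le C\Lambda^-+C\Big|\int z\,d\mu\Big|+C\int z^2d\mu+C\delta.
$$
By \eqref{gradU} we have $\int z^2d\mu\le C\int e/v$. Combining these bounds with Lemma \ref{hardy}(ii) for $b=1$, we obtain $\Lambda\le C\int e/v+C\delta$. If $R_0$ is large, the part of this integral outside $B_{R_0}$ is absorbed into the left side.
\end{proof}

\subsection{Estimates under orthogonality conditions}
We set $s=p$ if $p<2$ and $s=3/2$ if $p\ge2$. We also set
$$
\bar\delta=\delta^{\min\{1,p'/2\}},\qquad\tau=\int|z|\,d\mu.
$$

\begin{proposition}\label{orth}
Consider a sequence of functions $u$ as above with $\delta\to0$, $\Lambda\to0$, and $\int z\zeta\,d\mu=0$ for all $\zeta\in\mathcal Z$. Then, eventually along the sequence,
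\begin{equation}\label{orth1}
\tau\le C(\Lambda^{1/s}+\bar\delta),\qquad\int z^2d\mu\le C(\Lambda+\delta)^{1+\vartheta},\qquad\|\nabla w\|_p^p\le C(\Lambda+\delta).
\end{equation}
Here $\vartheta>0$ depends only on $n$ and $p$, and $C$ is independent of the index.
\end{proposition}

\begin{proof}
\emph{Step 1: for $0<t\le1$ and $b_t(y)=(1+|y|/t)^{s-2}$, we have}
\begin{equation}\label{gard}
X_t:=\int b_t(z)e\le C\big(\tau^2+t^{2-s}\Lambda+\bar\delta^2\big).
\end{equation}
Apply Lemma \ref{picone} with $\beta(y)=y\,b_t(y)\chi(y)$. Here $\chi$ is a fixed cut-off function, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. We have $|\beta|\le t^{2-s}$ and $|\beta'|\le Cb_t$ everywhere. Moreover $\beta'\ge(s-1)b_t$ for $|y|\le\frac14$, while $b_t\le Ct^{2-s}$ for $|y|\ge\frac14$.

The test function satisfies $|\nabla\phi|\le Cb_t(z)(|z||\nabla U|+|Y|)$. As in \eqref{V4}, this gives $\|\nabla\phi\|_p^{\max\{2,p\}}\le CX_t$. With $g=b_t(z)z^2$, Lemmas \ref{picone} and \ref{hardy}(ii) then yield
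$$
X_t\le Ct^{2-s}\Lambda+C\int g\,d\mu+C\delta X_t^{1/\max\{2,p\}}.
$$
By interpolation, $\sqrt g\le|z|$, and Lemma \ref{hardy}(ii),
\begin{equation}\label{interp}
\int g\,d\mu\le\epsilon\|g\|_{L^\kappa(\mu)}+C_\epsilon\Big(\int\sqrt g\,d\mu\Big)^2\le C\epsilon X_t+C_\epsilon\tau^2.
\end{equation}
Now \eqref{gard} follows from Young's inequality.

\medskip\noindent\emph{Step 2: the bound on $\tau$.}
Note that $\tau\le C\Lambda^{1/2}\to0$. If the bound fails, then $\Lambda=o(\tau^s)$ and $\bar\delta=o(\tau)$ along a subsequence. By \eqref{gard}, for every fixed $K\ge1$,
\begin{equation}\label{XK}
\limsup\tau^{-2}X_{K\tau}\le C,
\end{equation}
with $C$ independent of $K$. Taking $K=1$, we see that $\hat z=z/\tau$ is bounded in $L^s(\mu)$.

On a compact subset of $\R^n\setminus\{0\}$, we have $d\simeq|\nabla z|^2$ where $|\nabla z|\le1$, and $d\simeq|\nabla z|^p\ge|\nabla z|^s$ elsewhere. So on such a set
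$$
|\nabla\hat z|^s\le(1+|\hat z|)^s+C\tau^{-2}b_\tau(z)d+C\tau^{-s}d.
$$
Hence, up to a subsequence, $\hat z\to\zeta$ weakly in $W^{1,s}_{\rm loc}(\R^n\setminus\{0\})$, almost everywhere, and strongly in $L^1(\mu)$. The limit satisfies $\int|\zeta|\,d\mu=1$ and is orthogonal to $\mathcal Z$.

Since $\Lambda\to0$, we may assume that $Y\to0$ a.e. By Egorov's theorem and weak lower semicontinuity, \eqref{XK} implies
$$
\int(1+|\zeta|/K)^{s-2}\big(U^2|\nabla U|^{p-2}|\nabla\zeta|^2+U^{p^*}\zeta^2\big)\le C.
$$
Letting $K\to\infty$, we find that $\zeta\in L^2(\mu)$ and $\mathcal E(\zeta,\zeta)<\infty$.

If $\varphi$ is as in Lemma \ref{nondeg}, then Lemma \ref{linearize} applies with $\Theta$ constant. Dividing by $\tau$ and using $\Lambda+\delta=o(\tau)$, we see that $\zeta$ satisfies the equation in Lemma \ref{nondeg}. Hence $\zeta\in\mathcal Z$, so $\zeta=0$, a contradiction.

\medskip\noindent\emph{Step 3: the other two bounds.}
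By Step 2, $\|z\|_{L^1(\mu)}\le C(\Lambda+\delta)^\alpha$ for some $\alpha=\alpha(p)>\frac12$. By Lemma \ref{hardy}(ii) with $b=1$, $\|z\|_{L^{2\kappa}(\mu)}\le C\Lambda^{1/2}$. Interpolation gives the second bound in \eqref{orth1}.

If $p\ge2$, the third bound follows from $|\nabla w|^p\le Ce$. Let $p<2$ and $t=\Lambda^{1/p}+\delta$, which we may assume to be positive. By \eqref{gard} and Step 2, $X_t\le Ct^2$, that is, $\int(t+|z|)^{p-2}e\le Ct^p$. It follows that
$$
\int(t+|z|)^p|\nabla U|^p\le Ct^p.
$$
According to whether $|Y|$ is larger than $|\nabla U|$, smaller than $(t+|z|)|\nabla U|$, or in between, we have
$$
|Y|^p\le Cd+(t+|z|)^p|\nabla U|^p+C(t+|z|)^{p-2}d.
$$
Thus $\|\nabla w\|_p^p\le Ct^p\le C(\Lambda+\delta)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

If $\delta(u)$ is bounded away from zero, the conclusion holds with $k=0$. Arguing by contradiction, it is therefore enough to consider a sequence of functions $u$ with $\delta=\delta(u)\to0$, and to prove the estimates along a subsequence with constants independent of the index. We omit the index and pass to subsequences freely.

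Let $U_1,\dots,U_k$ be given by Proposition \ref{struwe}, with $\lambda_1\le\dots\le\lambda_k$. If $k=0$, testing with $u$ gives $\|\nabla u\|_p^{p-1}\le C\delta$, and the conclusion follows. So let $k\ge1$. We denote by $z_i,w_i,e_i,\Lambda_i,\Lambda_i^-,\mu_i$ the quantities of Section \ref{sec:exc} relative to $U_i$.

\subsection{Choice of the bubbles}
Work in the frame of $U_i$. Let $\zeta_0,\dots,\zeta_n$ be a basis of $\mathcal Z$, and consider the continuous map
$$
(\lambda,x_0)\mapsto\Big(\int\min\Big\{\frac{\lambda^{\frac{n-p}p}u(x_0+\lambda x)}{U(x)}-1,\,1\Big\}\zeta_l\,d\mu\Big)_{l=0}^n.
$$
Since $u\to U$ in $L^1_{\rm loc}$, it converges uniformly near $(1,0)$ to the same map with $U$ in place of $u$. For the limit map the truncation is inactive. It is $C^1$, it vanishes at $(1,0)$, and its differential there is invertible, being a Gram matrix up to a change of basis. By degree theory, our maps have zeros converging to $(1,0)$.

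Changing each $U_i$ accordingly, we may assume that $z_i$ is orthogonal to $\mathcal Z$ in the frame of $U_i$. The conclusions of Proposition \ref{struwe} still hold.

We claim that $\Lambda_i\to0$. By dominated convergence, $\int(|\nabla U_i|^p+U_i^{p^*})z_i^2\to0$. For $j\ne i$ we have
$$
\{z_i<1\}\subset\{z_j<-\tfrac12\}\cup\{U_j\le4U_i\},
$$
so $\int_{\{z_i<1\}}|\nabla U_j|^p\to0$ by Lemma \ref{two}. Since $\nabla w_i=\nabla u-\nabla U_i$ on $\{z_i<1\}$ and $\nabla w_i=\nabla U_i$ a.e.\ on $\{z_i=1\}$, we get $\|\nabla w_i\|_p\to0$. The claim follows from \eqref{equiv}.

We set
$$
\varepsilon=\delta+\sum_i\Lambda_i\to0.
$$
By Propositions \ref{core} and \ref{orth},
\begin{equation}\label{small}
\int z_i^2d\mu_i\le C\varepsilon^{1+\vartheta},\qquad\Lambda_i^-\le C(\varepsilon^{1+\vartheta}+\delta),\qquad\|\nabla w_i\|_p^p\le C\varepsilon.
\end{equation}

\subsection{The excess controls the interactions and the distance}
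The Sobolev inequality, applied to $U_j(z_j-\frac12)_+$ and to $U_i(-z_i-\frac14)_+$, gives
$$
\|U_j\|^p_{L^{p^*}(\{z_j=1\})}\le C\Lambda_j,\qquad\|U_i\|^p_{L^{p^*}(\{z_i\le-1/2\})}\le C\Lambda_i^-.
$$
At a point where $U_i>4U_j$, either $z_i\le-\frac12$, or $u>U_i/2>2U_j$ and hence $z_j=1$. By Lemma \ref{two},
\begin{equation}\label{Q}
Q_{ij}\le C(\Lambda_j+\Lambda_i^-)\qquad\text{for }j<i.
\end{equation}

Let $\sigma=\max_iU_i$, and partition $\R^n$ into measurable sets $D_i$ on which $\sigma=U_i$. By Lemma \ref{two} and \eqref{Q},
\begin{equation}\label{summax}
\Big\|\nabla\Big(\sum_iU_i-\sigma\Big)\Big\|_p^p\le C\sum_{i\ne j}Q_{ij}\le C\varepsilon.
\end{equation}
In particular, $f=(u-2\sigma)_+$ tends to zero in $L^{p^*}$. On $\{f>0\}$ every $z_i$ equals $1$, so
$$
\int_{\{f>0\}}(|\nabla\sigma|^p+\sigma^{p^*})\le\varepsilon.
$$
Testing the equation of $u$ with $f$, we get $\|\nabla f\|_p^p\le C\varepsilon+C\|f\|_{p^*}^{p^*}$. The last term is absorbed by the Sobolev inequality, so $\|\nabla f\|_p^p\le C\varepsilon$. Since $u-\sigma=w_i+f$ on $D_i$, it follows from \eqref{small} and \eqref{summax} that
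\begin{equation}\label{dist}
\|\nabla(u-\sigma)\|_p^p+\Big\|\nabla\Big(u-\sum_iU_i\Big)\Big\|_p^p\le C\varepsilon.
\end{equation}

\subsection{The deficit controls the excess}
We now prove that $\varepsilon\le C\delta$. In view of \eqref{summax} and \eqref{dist}, this gives \eqref{stab}.

Suppose instead that $\delta=o(\varepsilon)$. We may assume that all the ratios $\Lambda_i/\varepsilon$ converge. Let $i$ be the first index for which the limit is positive. We work in the frame of $U_i$ and drop the subscript $i$ from $z_i,w_i,e_i$. We shall prove that
\begin{equation}\label{goal}
\int_{B_{R_0}}e=o(\varepsilon),
\end{equation}
which contradicts \eqref{core1}.

\medskip\noindent\emph{Step 1: cutting out the smaller bubbles.}
For $j\ne i$ there are two possibilities. Either $U_j\to0$ in $C^1_{\rm loc}$, or $\lambda_j\to0$ and $x_j$ stays bounded. Let $\mathcal J$ be the set of indices of the second kind. If $j\in\mathcal J$ then $j<i$, so $\Lambda_j=o(\varepsilon)$. By \eqref{Q} and \eqref{small}, also $Q_{ij}=o(\varepsilon)$.

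Let $K=4U(0)$ and
$$
\theta=\prod_{j\in\mathcal J}\min\{(2-U_j/K)_+,1\}.
$$
On $B_{2R_0}\cap\{\theta>0\}$ we have $U_j<2K\le CU$ for every $j\in\mathcal J$. Hence Lemma \ref{two} gives
\begin{equation}\label{theta}
\int_{B_{2R_0}\cap\{\theta>0\}}\Big(|\nabla\theta|^p+\sum_{j\in\mathcal J}|\nabla U_j|^p\Big)=o(\varepsilon).
\end{equation}

\medskip\noindent\emph{Step 2: the bad set.}
Let $\mathcal B=B_{2R_0}\cap(\{z=1\}\cup\{\theta<1\})$. We claim that
\begin{equation}\label{bad}
\int_{\mathcal B}(1+e)=o(\varepsilon),\qquad\int_{\mathcal B\cap\{\theta>0\}}(|\nabla u|^p+u^{p^*})\le C\varepsilon.
\end{equation}
On $B_{2R_0}\cap\{z=1\}$ we have $e\le C$, and this set has measure at most $C\int z^2d\mu=o(\varepsilon)$.

At a point where $z<1$ and $\theta<1$, there is $j\in\mathcal J$ with $U_j>K$. Then $u<2U<U_j/2$, so $z_j<-\frac12$. At almost every such point,
$$
1+e\le C(1+|\nabla u|^p)\le Ce_j.
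$$
Since $\Lambda_j=o(\varepsilon)$, the first bound in \eqref{bad} follows.

On $B_{2R_0}\cap\{\theta>0\}$ all the bubbles are bounded, and so are the gradients of those with index outside $\mathcal J$. The second bound thus follows from $|\mathcal B|=o(\varepsilon)$, \eqref{theta}, \eqref{dist} and the Sobolev inequality.

\medskip\noindent\emph{Step 3: a Caccioppoli inequality.}
Let $0\le\chi\in C_c^\infty(B_{2R_0})$ be equal to $1$ on $B_{R_0}$, and use $\phi=\chi\theta w$ in \eqref{diff}. Both $\phi$ and $\nabla\phi$ vanish a.e.\ on $\{\theta=0\}$. By \eqref{theta} and \eqref{bad},
$$
\int_{\mathcal B}(|\nabla\phi|^p+|\phi|^{p^*})=o(\varepsilon).
$$
By H\"older's inequality and \eqref{bad}, the set $\mathcal B$ contributes $o(\varepsilon)$ to both sides of \eqref{diff}.

In $B_{2R_0}\setminus\mathcal B$ we have $\theta=1$ and $u=U+w$. Therefore
$$
c\int_{B_{R_0}\setminus\mathcal B}\DD(\nabla U,\nabla w)\le\int|a(\nabla U+\nabla w)-a(\nabla U)|\,|w|\,|\nabla\chi|+C\int z^2d\mu+o(\varepsilon).
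$$
On the support of $\nabla\chi$ we have $|w|\le C|z||\nabla U|$. By \eqref{V3}, for every $\epsilon>0$ the first term on the right is at most $\epsilon\Lambda_i+C_\epsilon\int z^2d\mu$. By \eqref{small}, the right side is thus $o(\varepsilon)$. Together with \eqref{equiv}, \eqref{small} and \eqref{bad}, this proves \eqref{goal}.

\subsection{Conclusion}
It remains to prove \eqref{loj} and the statement for $k=1$. Testing with $u$ gives $I(u)=\frac1n\int u^{p^*}+O(\delta)$. On $D_i$,
$$
u^{p^*}=U_i^{p^*}\big(1+p^*z_i+O(z_i^2)\big)+O(f^{p^*}).
$$
Outside $D_i$ we have $U_i\le\sum_jU_j-\sigma$, so $\mu_i(\R^n\setminus D_i)\le C\varepsilon$ by \eqref{summax}. Using \eqref{core2}, we conclude that $|I(u)-kI(U)|\le C\varepsilon\le C\delta$.

For the upper bound in \eqref{loj}, we first note that $I(\sigma)\le kI(U)$. Indeed,
$$
I(\max\{g,U_j\})=I(g)+I(U_j)-I(\min\{g,U_j\})\qquad\text{for }0\le g\in\Dp.
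$$
If $0\le\phi\le U_j$, the sharp Sobolev inequality gives
$$
\int H^p(\nabla\phi)\ge\|U\|_{p^*}^{p^*-p}\|\phi\|_{p^*}^p\ge\int\phi^{p^*},
$$
so $I(\phi)\ge0$. The assertion follows by induction on $k$.

Next, by the convexity of $V$ and of $y\mapsto y^{p^*}$,
\begin{align*}
I(u)-I(\sigma)&\le\int a(\nabla u)\cdot\nabla(u-\sigma)-\int\sigma^q(u-\sigma)\\
&\le\delta\|\nabla(u-\sigma)\|_p+\int(u^q-\sigma^q)(u-\sigma)\\
&\le C\delta^{1+1/p}+C\sum_i\int z_i^2d\mu_i+C\|f\|_{p^*}^{p^*}.
\end{align*}
After decreasing $\vartheta$, the right side is at most $C\delta^{1+\vartheta}$. This proves \eqref{loj}.

Finally, let $k=1$, $U_1=U$, and $X=\int\DD(\nabla U,\nabla(u-U))\to0$. By Lemma \ref{hardy}(i) with $\phi=u-U$ and \eqref{equiv}, we have $\Lambda+\|\nabla f\|_p^p\le CX$. Using $\phi=u-U$ in \eqref{diff}, together with \eqref{V4}, we get
$$
X\le C\int z^2d\mu+CX^{p^*/p}+C\delta X^{1/\max\{2,p\}}.
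$$
By \eqref{interp} with $b=1$ and \eqref{orth1},
$$
\int z^2d\mu\le C\epsilon X+C_\epsilon(X^{2/s}+\bar\delta^2).
$$
Hence $X\le C\bar\delta^2$, and \eqref{V4} yields $\|\nabla(u-U)\|_p\le C\delta^{1/\max\{1,p-1\}}$. This finishes the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{sharp}}\label{sec:sharp}

As in \cite{FG}, we correct a pair of distant bubbles so that the deficit becomes as small as their interaction. Here the correction is obtained by monotone iteration.

\medskip\noindent\emph{Step 1: fundamental solutions cannot be added.}
Let $\Gamma=H_0^{-\gamma}$. We claim that there is $y\in\R^n$ with $H_0(y)=1$ such that $G=\Gamma(\cdot-y)+\Gamma(\cdot+y)$ does not satisfy $\Delta_p^HG=0$ in any neighborhood of the origin.

The function $G$ is even, and $D^2G(0)=2D^2\Gamma(y)$. This matrix is invertible, because $D^2H_0(y)$ is nonnegative with kernel $\R y$, while $\nabla H_0(y)\cdot y=1$. Suppose that ${\rm tr}(D^2V(\nabla G)D^2G)=0$ in a punctured neighborhood of the origin. Letting $x\to0$ along rays and using homogeneity, we find
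$$
{\rm tr}\big(D^2V(\xi)D^2\Gamma(y)\big)=0\qquad\text{for all }\xi\ne0.
$$
If this holds for every $y$, then after a linear change of variables $\Gamma$ is a positive harmonic function in $\R^n\setminus\{0\}$, homogeneous of degree $-\gamma$. Its restriction to the sphere is a positive eigenfunction of the Laplace--Beltrami operator, so it is constant and $\gamma=n-2$. Hence $p=2$ and $H^2$ is quadratic, which is excluded.

\medskip\noindent\emph{Step 2: the construction.}
Let $U_\pm=U(\cdot\mp Ry)$ and $\sigma=\max\{U_+,U_-\}$. Let $\mathcal C$ be the union of the two sets $\{H_0(x\mp Ry)<K\}$, where $K$ is a large constant and $R\gg K$. Define $F(x,t)=\sigma(x)^q$ for $x\in\mathcal C$, and $F(x,t)=t^q$ otherwise. Starting from $u_0=\sigma$, let $u_{l+1}\in\Dp$ solve
$$
-\Delta_p^Hu_{l+1}=F(x,u_l).
$$
By the comparison principle, $\sigma\le u_1\le u_2\le\dots$.

We use the estimate of Kilpel\"ainen and Mal\'y \cite{KM}: if $\phi\in\Dp$ solves $-\Delta_p^H\phi=g\ge0$, then
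$$
\phi(x)\le C\int_0^\infty\Big(r^{p-n}\int_{B_r(x)}g\Big)^{\frac1{p-1}}\frac{dr}r.
$$
Recall that $U^q\simeq(1+|x|)^{-n-p'}$. Fix $C_1$ such that
$$
\sigma^q\le g_0:=C_1\sum_\pm(1+|x\mp Ry|)^{-n-p'/2}.
$$
By the estimate above, $g\le g_0$ implies $\phi\le C_0\sigma$, with $C_0\ge1$ independent of $K$ and $R$. If $K$ is large, then $(C_0\sigma)^q\le g_0$ outside $\mathcal C$. By induction, $u_l\le C_0\sigma$ for all $l$. Hence $u_l$ converges to a solution $u=u_R\in\Dp$ of $-\Delta_p^Hu=F(x,u)$, with $\sigma\le u\le C_0\sigma$.

\medskip\noindent\emph{Step 3: the deficit.}
Translate so that $U_+=U$. Then $\sigma=U$ on $\mathcal W=\{H_0<R\}$. We denote by $U(r)$ the value of $U$ on $\{H_0=r\}$, and assume $U(K)\le1$. Let $t=C_0U(R)$ and $0<\alpha<\min\{1,p'/\gamma\}$, and set
$$
\bar U=\Phi(U),\qquad\Phi(r)=r+t\big(1+\min\{r,U(K)\}^\alpha\big).
$$
The function $\Phi$ is concave. In $\mathcal W$ we have $t\le C_0U$ and $1\le\Phi'(U)\le1+C_0$. In the sense of distributions,
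$$
-\Delta_p^H\bar U=\Phi'(U)^{p-1}U^q-\big((\Phi')^{p-1}\big)'(U)H^p(\nabla U).
$$
The right side is at least $U^q$. In $\mathcal W\setminus\mathcal C$, by \eqref{gradU}, it is at least $U^q+ct\,U^\alpha H_0^{p'}U^{q-1}$. On the other hand, $\bar U^q\le U^q+CtU^{q-1}$ in $\mathcal W$. The constants $c$ and $C$ do not depend on $K$ or $R$.

Since $U^\alpha H_0^{p'}\to\infty$ at infinity, for $K$ large we obtain $-\Delta_p^H\bar U\ge F(x,\bar U)$ in $\mathcal W$. Also $\bar U\ge C_0\sigma$ on $\partial\mathcal W$. By induction, $u_l\le\bar U\le U+2t$ in $\mathcal W$. The same argument applies around $U_-$, and $C_0\sigma\le t$ outside the two regions. Thus
$$
0\le u-\sigma\le\min\{2t,C_0\sigma\}\qquad\text{in }\R^n.
$$
Since $\Delta_p^Hu+u^q=(u^q-\sigma^q)1_{\mathcal C}$, we conclude that
\begin{equation}\label{defex}
\delta(u)\le CR^{-\gamma}.
\end{equation}
Moreover $u-U_+-U_-\to0$ in $L^{p^*}$, so the energy of $u$ converges to twice that of a bubble. In particular $u$ is not a bubble for large $R$, and $\delta(u)>0$.

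\medskip\noindent\emph{Step 4: the distance.}
By \eqref{defex}, it suffices to exclude that
$$
\Big\|\nabla u-\sum_{i=1}^k\nabla\tilde U_i\Big\|_p^p=o(R^{-\gamma})
$$
for some bubbles $\tilde U_i$, along a sequence $R\to\infty$. If this holds, then
$$
k\int U^{p^*}\le\int\Big(\sum_i\tilde U_i\Big)^{p^*}\to2\int U^{p^*},
$$
so $k\le2$. Taking weak limits after translating by $\pm Ry$, we see that $k=2$, that both scales tend to $1$, and that the centers are $\pm Ry+o(1)$.

Let $\hat u(x)=R^\gamma u(Rx)$. This rescaling multiplies $\|\nabla\cdot\|_p^p$ by $R^\gamma$. Hence $\nabla\hat u\to c_{n,p}\nabla G$ in $L^p$ near the origin. There $\hat u$ is bounded and $-\Delta_p^H\hat u=R^{-p'}\hat u^q\to0$. So $\Delta_p^HG=0$ near the origin, contradicting Step 1.\qed

\section{Proof of Theorem \ref{thmflow}}\label{sec:flow}

We call $\su:[0,\infty)\to\Dp$, with $\su\ge0$, an \emph{energy solution} of \eqref{flow} if the following hold:
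\begin{itemize}
\item[$(i)$] $f=\su^{p^*/2}$ belongs to $W^{1,2}_{\rm loc}([0,\infty);L^2(\R^n))$;
\item[$(ii)$] $\frac{2q}{p^*}\su^{p^*/2-1}\partial_tf=\Delta_p^H\su$ for a.e.\ $t$;
\item[$(iii)$] the function $D(t)=\int H^p(\nabla\su(t))$ satisfies, for all $t_1<t_2$,
$$
D(t_2)+\frac{4pq}{(p^*)^2}\int_{t_1}^{t_2}\|\partial_tf\|_2^2\,dt\le D(t_1).
$$
\end{itemize}
For $p=\frac{2n}{n+2}$, equation \eqref{flow} is the $L^2$ gradient flow of a convex functional. In that case the semigroup solution is an energy solution for every nonnegative initial datum in $\Dp$.

Let $N=\|f\|_2^2$. As long as $N>0$, set $\hat f=f/\sqrt N$ and $\mathcal R=D/N^{p/p^*}$. Testing with $\su$ gives $N'=-\frac{p^*}qD$, that is,
\begin{equation}\label{N}
(N^{p/n})'=-\frac{p^*-p}q\,\mathcal R.
\end{equation}
By the Sobolev inequality, $\mathcal R\ge c>0$. Hence $N$ vanishes at a finite time $T$.

We use $r=-\log N$ as a new time variable, so that $r\to\infty$ as $t\uparrow T$. Since $\|\partial_tf\|_2^2=(N')^2/(4N)+N\|\partial_t\hat f\|_2^2$, condition $(iii)$ shows that $\mathcal R$ is nonincreasing and that
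$$
\frac d{dr}\log\mathcal R\le-c\|\partial_r\hat f\|_2^2\qquad\text{a.e.}
$$
This is the monotonicity of Berryman and Holland \cite{BH}. The function $u=(D/N)^{1/(p^*-p)}\su$ satisfies
$$
\int H^p(\nabla u)=\int u^{p^*}=nI(u)=\mathcal R^{n/p},\qquad\Delta_p^Hu+u^q=2\mathcal R^{\frac n{2p}}u^{p^*/2-1}\partial_r\hat f.
$$
Since $p^*\ge2$, H\"older's inequality applies, and we obtain for a.e.\ $r$
$$
\delta(u)\le C\|\partial_r\hat f\|_2,\qquad\frac d{dr}I(u)\le-c\|\partial_r\hat f\|_2^2.
$$
In particular, $\delta(u)\to0$ along a sequence $r_l\to\infty$. By \eqref{loj}, $I(u)$ decreases to $kI(U)$ for some integer $k\ge1$.

Let $g=I(u)-kI(U)\ge0$. When $r$ is large and $\delta(u)$ is small, the integer given by Theorem \ref{main} must be $k$. When $\delta(u)$ is not small, the next inequality is trivial. So, for a.e.\ large $r$,
$$
g\le C\delta(u)^{1+\vartheta}\le C\|\partial_r\hat f\|_2^{1+\vartheta},\qquad\text{and hence}\qquad-\frac d{dr}\,g^{\frac\vartheta{1+\vartheta}}\ge c\|\partial_r\hat f\|_2.
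$$
(If $g$ reaches zero, then $\hat f$ is constant from that time on.) Since $g$ is monotone, it follows that $\int^\infty\|\partial_r\hat f\|_2\,dr<\infty$. Therefore $\hat f$ converges in $L^2$, and $u$ converges in $L^{p^*}$.

Along $r_l$, the sums $\sum_{i=1}^kU_i$ given by Theorem \ref{main} then converge in $L^{p^*}$. As the bubbles are positive, each $U_i^{p^*}$ is tight and equi-integrable, so its parameters stay in a compact set. Since $Q_{ij}\to0$, we must have $k=1$, and the limit of $u$ is a bubble. The energies converge as well, so the convergence is strong in $\Dp$ by the strict convexity of $V$.

Finally, \eqref{N} and the convergence of $\mathcal R$ give
$$
(T-t)\frac DN=(T-t)\,\mathcal RN^{-p/n}\to\frac q{p^*-p},
$$
and the theorem follows.\qed

\appendix

\section{Nondegeneracy of the anisotropic bubbles}\label{app}

We prove Lemma \ref{nondeg} by separation of variables, as is done for the Euclidean norm in \cite{PV,FZ}. Write $x=\rho\omega$, with $\rho=H_0(x)$ and $\omega\in S=\{H_0=1\}$. Then $dx=\rho^{n-1}d\rho\,d\varsigma(\omega)$, where $\varsigma$ is a multiple of the cone measure of $S$. We regard $U$ as a function of $\rho$. Since $H(\nabla H_0)=1$ and $\nabla H(\nabla H_0(x))=\omega$,
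$$
A=|U'|^{p-2}\big[(p-1)\,\omega\otimes\omega+D^2H(\nabla H_0)\big],\qquad D^2H(\nabla H_0)\nabla H_0=0.
$$
The angular part of $\mathcal E$ is therefore the form
$$
\psi\mapsto\int_SD^2H(\nabla H_0)\nabla\psi\cdot\nabla\psi\,d\varsigma\qquad\text{on }L^2(\varsigma).
$$
Under the Gauss map of $S$, this is $n-1$ times the Dirichlet form of the Hilbert--Brunn--Minkowski operator of $\{H_0\le1\}$. By a theorem of Hilbert (see \cite[Section 5]{KoMi}), its spectrum is discrete and has the following structure. The eigenvalue $0$ is simple. The next eigenvalue is $n-1$, and its eigenspace is spanned by $\partial_1H_0,\dots,\partial_nH_0$.

Let $\psi$ be an eigenfunction with eigenvalue $\nu$. Set $y(\rho)=\int_S\zeta(\rho\omega)\psi(\omega)\,d\varsigma$ and $W=\rho^{n-1}U^2|U'|^{p-2}$. Then
\begin{equation}\label{ode}
-(p-1)(Wy')'+\nu\rho^{-2}Wy=(p^*-p)\rho^{n-1}U^{p^*}y\qquad\text{in }(0,\infty).
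\end{equation}

Let first $\nu\ge n-1$. Since $\mathcal E(\zeta,\zeta)<\infty$, we have $\int\rho^{-2}Wy^2\,d\rho<\infty$. The positive function $y_1=-U'/U$ solves \eqref{ode} with $\nu=n-1$, because $y_1\partial_lH_0$ solves \eqref{lin}. For $\chi\in C_c^\infty(0,\infty)$, test the equation of $y$ with $\chi^2y$ and that of $y_1$ with $\chi^2y^2/y_1$. Subtracting, we get
$$
(p-1)\int Wy_1^2\Big|\Big(\frac{\chi y}{y_1}\Big)'\Big|^2+(\nu-n+1)\int\frac W{\rho^2}\chi^2y^2=(p-1)\int W(\chi')^2y^2.
$$
Take $\chi=1$ on $[1/L,L]$ with $|\chi'|\le C/\rho$, and let $L\to\infty$. The right side tends to zero. Hence $y=0$ if $\nu>n-1$, and $y$ is a multiple of $y_1$ if $\nu=n-1$.

Let now $\nu=0$. Testing with radial functions equal to $1$ near the origin shows that $Wy'\to0$ as $\rho\to0$. The function $y_0=1-p/v$ also solves \eqref{ode}, and $Wy_0'=O(\rho^n)$. Since $\zeta\in L^1(\mu)$, we have $\liminf_{\rho\to0}\rho^n|y|=0$. So the Wronskian $W(y'y_0-yy_0')$, which is constant, vanishes, and $y$ is a multiple of $y_0$. This proves that $\zeta\in\mathcal Z$.\qed

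\end{document}
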